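\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm,esint,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\osc}{\operatornamewithlimits{osc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title[Gradient regularity and level sets]{Gradient regularity and level sets for transmission problems with solution-dependent growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

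\begin{document}

\begin{abstract}
We study local minimizers of $\int F(u,|Du|)\,dx$, where $F$ is merely measurable in $u$ and its growth exponent may vary with $u$ over any compact subinterval of $(1,\infty)$. The model is the transmission functional $\int(|Du^+|^p+|Du^-|^q)\,dx$. We prove in every dimension that the field
$$
\big(|Du|\,F_s(u,|Du|)-F(u,|Du|)\big)^{1/2}\,\frac{Du}{|Du|}
$$
is H\"older continuous, although $Du$ need not be continuous. For the model, the gradient of each phase is therefore H\"older continuous up to the whole free boundary, singular points included. In the plane we show that the singular points are isolated and that the free boundary has locally finite length. In dimension three we prove the Morse--Sard theorem for $p$-harmonic functions, for all $1<p<\infty$ and on every Riemannian manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section:intro}

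\subsection{Background}
Colombo, Kim and Shahgholian \cite{CKS} introduced the functional
\begin{equation}\label{eq:J}
J(v,\Omega)=\int_\Omega\big(|Dv^+|^p+|Dv^-|^q\big)\,dx,\qquad p,q\in(1,\infty),
\end{equation}
as a model for media whose law of conduction switches across an unknown level set. They proved that local minimizers are H\"older continuous, that flat free boundaries are $C^{1,\alpha}$, and that the free boundary is flat near $\Delta_pu^+$-almost every point. They left open the Lipschitz continuity of minimizers, raised the finiteness of the $H^{n-1}$-measure of the free boundary as a further problem, and proposed to let the exponent depend on $u$ in a more general way.

Kim and Shahgholian \cite{KS} later reached every H\"older exponent below one, provided that $|p-q|$ is small in terms of that exponent. Lipschitz bounds are known for two-phase problems with the same $p$-Laplacian on both sides \cite{DK,FL}, and for two different linear operators in the plane \cite{CDS}. Gradient continuity for functionals with non-standard growth, as in \cite{CM,HO}, rests on a modulus of continuity of the integrand that offsets the variation of its growth. The integrand in \eqref{eq:J} has no such modulus.

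Our aim is to show that, when the growth is governed by the solution itself, the $C^{1,\alpha}$ theorem of Ural'tseva \cite{Ura} and Uhlenbeck \cite{Uhl} has a counterpart that requires neither continuity of the integrand nor closeness of the exponents. We then turn to the geometry of the level sets.

Let $\Omega\subset\R^n$, $n\ge2$, be a domain. Let $f:\R\times(0,\infty)\to(0,\infty)$ be a Borel function such that $f(t,\cdot)$ is of class $C^1$ for each $t$, and
\begin{equation}\label{eq:H}
\lambda\le\frac{sf_s(t,s)}{f(t,s)}\le\Lambda,\qquad \frac1L\le f(t,1)\le L,
\end{equation}
for some constants $0<\lambda\le1\le\Lambda$ and $L\ge1$. We consider
\begin{equation}\label{eq:F}
\cF(v,\Omega)=\int_\Omega F(v,|Dv|)\,dx,\qquad F(t,s)=\int_0^sf(t,\sigma)\,d\sigma .
\end{equation}
This class contains $J$. More generally it contains $F=\omega(t)s^{p(t)}$ whenever $\omega$ and $p-1$ are Borel functions bounded between positive constants, so there may be infinitely many phases. It also contains $F=s^p+\omega(t)s^q$ for all $p,q\in(1,\infty)$ and every bounded Borel function $\omega\ge0$.

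\begin{defn}\label{defn:min}
A function $u\in W^{1,1}_{loc}(\Omega)$ is a local minimizer of $\cF$ if, for every ball $B\Subset\Omega$, we have $\cF(u,B)<\infty$ and $\cF(u,B)\le\cF(v,B)$ for all $v\in u+W_0^{1,1}(B)$.
\end{defn}

The local minimizers of \cite{CKS} satisfy this definition. With a function $u$ we associate the vector field
\begin{equation}\label{eq:V}
V_u=\sqrt{e(u,|Du|)}\,\frac{Du}{|Du|},\qquad e(t,s)=sf(t,s)-F(t,s),
\end{equation}
with $V_u=0$ where $Du=0$. For $F=s^p$ this is a multiple of the familiar field $|Du|^{(p-2)/2}Du$. For $J$ one has
$$
|V_u|^2=(p-1)|Du^+|^p+(q-1)|Du^-|^q .
$$

\subsection{Main results}
The first and principal result is the H\"older continuity of this field across all interfaces.

\begin{thm}\label{thm:main}
Assume \eqref{eq:H}, and let $u$ be a local minimizer of $\cF$. Then $u$ is locally Lipschitz and $V_u\in C^{0,\alpha}_{loc}(\Omega)\cap W^{1,2}_{loc}(\Omega)$. For every ball $B_{2R}\Subset\Omega$,
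\begin{equation}\label{eq:main}
\sup_{B_R}|V_u|^2+R^{2\alpha}[V_u]^2_{C^{0,\alpha}(B_R)}+R^2\fint_{B_R}|DV_u|^2\le C\fint_{B_{2R}}F(u,|Du|),
\end{equation}
where $\alpha\in(0,1)$ and $C$ depend only on $n$, $\lambda$ and $\Lambda$. Outside the relatively closed set $\Sigma(u)=\{V_u=0\}$, every level set of $u$ is a $C^{1,\alpha}$-hypersurface.
\end{thm}

\begin{rem}
The gradient itself is in general no better than bounded. For $F=\omega(t)^ps^p$, the minimizers are the functions $u$ for which $v=\int_0^u\omega$ is $p$-harmonic, and then $Du=Dv/\omega(u)$. Moreover, $V_u$ need not be of class $C^1$ even for $p$-harmonic functions \cite{KSi}.
\end{rem}

For the transmission problem this gives the following. No flatness or nondegeneracy is assumed.

\begin{cor}\label{cor:J}
Let $p,q\in(1,\infty)$, let $u$ be a local minimizer of $J$, and put $\beta=\alpha\min\{1,\frac2p,\frac2q\}$.
\begin{enumerate}[(a)]
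\item $Du^+$ and $Du^-$ extend from $\{u>0\}$ and $\{u<0\}$ as $C^{0,\beta}_{loc}$ fields to the closures of these sets in $\Omega$, and
$$
(p-1)|Du^+|^p=(q-1)|Du^-|^q
$$
at every point of $\partial\{u>0\}\cap\partial\{u<0\}\cap\Omega$.
\item Let $z\in\partial\{u>0\}\cap\Omega$. If $z\notin\Sigma(u)$, the free boundary is a $C^{1,\alpha}$-graph near $z$. If $z\in\Sigma(u)$, then $u(x)=O(|x-z|^{1+\beta})$.
\item If $\Omega=\R^n$ and $J(u,B_R)=o(R^{n+2\alpha})$ as $R\to\infty$, then $u$ is constant or, after a rigid motion, $u=c_+x_n^+-c_-x_n^-$ with $c_\pm>0$ and $(p-1)c_+^p=(q-1)c_-^q$.
\end{enumerate}
\end{cor}

The second result settles the problem of finite measure in the plane, for the whole class \eqref{eq:F}. The free boundary for $J$ is contained in the level set $\{u=0\}$.

\begin{thm}\label{thm:plane}
Let $n=2$, assume \eqref{eq:H}, and let $u$ be a nonconstant local minimizer of $\cF$. Then $\Sigma(u)$ is locally finite, $V_u$ vanishes to finite order at each of its points, and
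$$
\sup_{t\in\R}H^1(\{u=t\}\cap K)<\infty\qquad\text{for every compact }K\subset\Omega .
$$
Near $z\in\Sigma(u)$, the set $\{u=u(z)\}$ consists of $z$ and finitely many disjoint arcs ending at $z$, each of class $C^{1,\alpha}$ away from $z$.
\end{thm}

For $n\ge3$, as pointed out in \cite{CKS}, level sets are poorly understood already when $p=q$. A $p$-harmonic function is in general only $C^{1,\alpha}$, so Sard's theorem does not apply to it. Whether its critical values form a null set is recorded as unknown in \cite{AMMO} and \cite{BPP}, where this is an obstacle to the use of $p$-capacitary potentials on three-manifolds. Our last result answers the question in that dimension.

\begin{thm}\label{thm:sard}
Let $1<p<\infty$, and let $u$ be $p$-harmonic on a smooth Riemannian manifold of dimension three. Then $u(\{Du=0\})$ has Lebesgue measure zero. In particular, almost every level set of $u$ is a smooth surface.
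\end{thm}

Applying this in each phase, we see that $|u(\Sigma(u))|=0$ for every local minimizer of $J$ in $\R^3$.

\begin{rem}
For $n\ge3$ we do not prove that the particular level set $\partial\{u>0\}$ has locally finite $H^{n-1}$-measure. That question is tied to unique continuation for the $p$-Laplacian and is not resolved here.
\end{rem}

Let us describe the method and its sources. In one dimension $|V_u|^2$ is the conserved energy of du Bois-Reymond, which yields Lipschitz bounds even for Borel Lagrangians \cite{DF}. For smooth equations in higher dimensions it is a $P$-function in the sense of \cite{Mod,CGS}. Our key observation is that the whole field $V_u$ solves a first-order elliptic system, \eqref{eq:div}--\eqref{eq:curl} below, in which $F$ enters only through two bounded coefficients. No derivative of $F$ with respect to $u$ appears.

We study this system by means of the quadratic null Lagrangian that underlies second-order estimates for the $p$-Laplacian \cite{DPZZ,Sar}, and of the alternative between degenerate and nondegenerate scales from \cite{Uhl,GM}. The coefficients cannot be frozen at nondegenerate scales, so we first treat $|V_u|$ by the De Giorgi--Nash theorem, and then recover $V_u$ from its divergence and curl.

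In the plane the system makes the conjugate of $V_u$ quasiregular. For $p$-harmonic functions this approach is due to Bojarski--Iwaniec \cite{BI} and Manfredi \cite{Man}. In dimension three the same null Lagrangian, applied to the unit normal, produces the Gauss curvature of the level sets. The idea of controlling that term by the Gauss--Bonnet theorem is taken from Stern \cite{Ste} and from \cite{AMMO}, and we use it in a localized form.

\subsection{Outline}
Section \ref{section:basic} introduces the first-order system and its basic properties. In Section \ref{section:approx} we show that every local minimizer gives a solution of it. Section \ref{section:holder} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:J}. Theorem \ref{thm:plane} is proved in Section \ref{section:plane}, and Theorem \ref{thm:sard} in Section \ref{section:sard}.


\section{Basic Properties}\label{section:basic}

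Since $e(t,s)=\int_0^s\sigma f_s(t,\sigma)\,d\sigma$, assumption \eqref{eq:H} gives
\begin{equation}\label{eq:growth}
\lambda F\le e\le\Lambda F,\qquad \frac1L\min\{s^\lambda,s^\Lambda\}\le f(t,s)\le L\max\{s^\lambda,s^\Lambda\}.
\end{equation}
In particular $e(t,\cdot)$ is an increasing homeomorphism of $[0,\infty)$. If one of $s$, $f$, $F$, $e$ is bounded, is bounded away from zero, or tends to zero, then the same holds for the others, uniformly in $t$ and among all integrands satisfying \eqref{eq:H}. Define
\begin{equation}\label{eq:ab}
a=\frac{e}{sf}=\frac{e}{e+F},\qquad b=\frac{e}{s^2f_s}=a\,\frac{f}{sf_s}.
\end{equation}
By \eqref{eq:H} and \eqref{eq:growth}, there is $\theta=\theta(\lambda,\Lambda)\in(0,\frac12]$ such that
\begin{equation}\label{eq:theta}
\theta\le a\le1-\theta,\qquad\theta\le b\le\theta^{-1}.
\end{equation}

Given a field $V=(V^1,\dots,V^n)$ we write $\rho=|V|$ and $\nu=V/|V|$, with $\nu=e_n$ where $V=0$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $\theta$.

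\begin{lem}\label{lem:system}
Suppose that $F$ is smooth for $s>0$ and satisfies \eqref{eq:H}. Let $v$ be smooth, with $s=|Dv|>0$, and suppose that
$$
\dv\Big(f(v,s)\frac{Dv}{s}\Big)=F_t(v,s)+h .
$$
Then $V=V_v$ satisfies
\begin{align}
\dv V&=(1-2a)\,\nu\cdot D\rho+\rho k,\label{eq:div}\\
D_jV^i-D_iV^j&=(2b-1)(\nu^jD_i\rho-\nu^iD_j\rho),\label{eq:curl}
\end{align}
where $k=h/f$, and $a$, $b$, $f$ are evaluated at $(v,s)$.
\end{lem}

\begin{proof}
We have $Dv=s\nu$ and $\rho^2=sf-F$, so that
$$
D(\rho^2)=sD[f(v,s)]-sF_t\,\nu .
$$
The equation reads $\nu\cdot D[f(v,s)]+f\dv\nu=F_t+h$. The terms containing $F_t$ cancel, and we obtain $\nu\cdot D(\rho^2)=s(h-f\dv\nu)$. This means that $\rho\dv\nu=\rho k-2a\,\nu\cdot D\rho$, which is \eqref{eq:div}.

On the other hand, $D(\rho^2)=sf_sDs+se_t\,\nu$. Thus $Ds/s$ differs from $2bD\rho/\rho$ by a multiple of $\nu$. By the symmetry of $D^2v$,
$$
D_j\nu^i-D_i\nu^j=\frac{\nu^jD_is-\nu^iD_js}{s}=\frac{2b}{\rho}(\nu^jD_i\rho-\nu^iD_j\rho),
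$$
and \eqref{eq:curl} follows from $V=\rho\nu$.
\end{proof}

Let us set
$$
\cA=a\,\nu\otimes\nu+b\,(I-\nu\otimes\nu),\qquad Q(DV)=\sum_{i,j}D_iV^jD_jV^i-(\dv V)^2 .
$$
The matrix $\cA$ is symmetric, with eigenvalues in $[\theta,\theta^{-1}]$. For every $V\in W^{1,2}_{loc}$ and $\xi\in\R^n$ we have, in the sense of distributions,
\begin{equation}\label{eq:null}
\dv\big((V\cdot D)V-V\dv V\big)=Q(DV),\qquad\dv\big((\xi\cdot D)V-\xi\dv V\big)=0 .
\end{equation}
These identities are immediate for smooth fields, and follow in general by density. The next lemma expresses the ellipticity of the system.

\begin{lem}\label{lem:algebra}
Suppose that $V$ is differentiable and nonzero at a point where \eqref{eq:theta}, \eqref{eq:div} and \eqref{eq:curl} hold. Then at that point
\begin{gather}
(\nu\cdot D)V-\nu\dv V=2\cA D\rho-\rho k\nu,\label{eq:flux}\\
Q(DV)\ge c|DV|^2-C\rho^2k^2.\label{eq:coercive}
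\end{gather}
The same holds a.e.\ in $\{V\neq0\}$ for Sobolev fields.
\end{lem}

\begin{proof}
Rotate the coordinates so that $\nu=e_n$ at the point. The chain rule gives $D_jV^n=D_j\rho$ for all $j$. By \eqref{eq:curl}, the matrix $P=(D_jV^i)_{i,j<n}$ is symmetric, and $D_nV^i=2bD_i\rho$ for $i<n$. By \eqref{eq:div}, $D_nV^n-\dv V=2aD_n\rho-\rho k$. This proves \eqref{eq:flux}. Writing $D'=(D_1,\dots,D_{n-1})$, we also find
\begin{align*}
Q(DV)&=|P|^2+4b|D'\rho|^2+(D_n\rho)^2-\big((1-2a)D_n\rho+\rho k\big)^2,\\
|DV|^2&=|P|^2+(1+4b^2)|D'\rho|^2+(D_n\rho)^2 .
\end{align*}
Since $|1-2a|\le1-2\theta$, Young's inequality yields \eqref{eq:coercive}.
\end{proof}

\begin{defn}\label{defn:S}
We denote by $\cS_\theta(\Omega)$ the class of fields $V\in W^{1,2}_{loc}\cap L^\infty_{loc}(\Omega;\R^n)$ that satisfy \eqref{eq:div} and \eqref{eq:curl} a.e.\ with $k=0$, for some measurable functions $a$, $b$ obeying \eqref{eq:theta}.
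\end{defn}

On $\{V=0\}$ both $DV$ and $D\rho$ vanish a.e., so the system and the conclusions of Lemma \ref{lem:algebra} hold trivially there. The class is invariant under translations and dilations of the variable, and under multiplication by positive constants. Thus the different scalings of the phases are no longer visible.

\begin{lem}\label{lem:basic}
Let $V\in\cS_\theta(\Omega)$.
\begin{enumerate}[(a)]
\item $\dv(\cA D|V|^2)\ge c|DV|^2$ in the weak sense.
\item $\int\eta^2|DV|^2\le C\int|V-\xi|^2|D\eta|^2$ for all $\xi\in\R^n$ and $\eta\in C_c^\infty(\Omega)$.
\item For each unit vector $\xi$ we have $\dv(\cA D\rho)=\dv G$, with a field $G$ satisfying $|G|\le C\min\{1,|V-\xi|\}|DV|$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplying \eqref{eq:flux} by $\rho$ gives $(V\cdot D)V-V\dv V=\cA D|V|^2$. Hence (a) follows from \eqref{eq:null} and \eqref{eq:coercive}. For (b), apply the first identity in \eqref{eq:null} to $V-\xi$, test it with $\eta^2$, and use \eqref{eq:coercive} and Young's inequality. By \eqref{eq:flux} and the second identity in \eqref{eq:null}, the equation in (c) holds with
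$$
2G=((\nu-\xi)\cdot D)V-(\nu-\xi)\dv V .
$$
Finally, $|\nu-\xi|\le2$ and $|\nu-\xi|\le|1-\rho|+|V-\xi|\le2|V-\xi|$.
\end{proof}

We close the section with the classical results to be used. In (R1)--(R3), $\cA$ is any measurable symmetric matrix with eigenvalues in $[\theta,\theta^{-1}]$; see \cite[Chapter 8]{GT} and \cite[Chapter 7]{Giu}.
\begin{enumerate}
\item[(R1)] If $w\ge0$ and $\dv(\cA Dw)\ge0$ in $B_2$, then $\sup_{B_{3/2}}w\le C\int_{B_2}w$.
\item[(R2)] If $w\ge0$ and $\dv(\cA Dw)\le0$ in $B_1$, then $\int_{B_{1/2}}w\le C\inf_{B_{1/4}}w$.
\item[(R3)] There is $d=d(n,\theta)\in(n-2,n)$ such that, if $\dv(\cA Dw)=0$ in $B_{1/2}$, then $\int_{B_r}|Dw|^2\le Cr^d\int_{B_{1/2}}|Dw|^2$ for $r\le\frac12$.
\item[(R4)] Let $\mu>1$ and $\kappa\in[0,1]$. Suppose that $\mathbf a(x,t,0)=0$, that $D_\xi\mathbf a$ is symmetric with eigenvalues comparable to $(\kappa+|\xi|)^{\mu-2}$, that $|D_{x,t}\mathbf a|\le C(\kappa+|\xi|)^{\mu-2}|\xi|$, and that $|\mathbf b|\le C(1+|\xi|)^\mu$. Then bounded weak solutions $v\in W^{1,\mu}$ of $\dv\mathbf a(x,v,Dv)=\mathbf b(x,v,Dv)$ have a locally H\"older continuous gradient, with estimates depending only on these data and on $\sup|v|$; see \cite{Tol}. If $\kappa>0$ and $\mathbf a$, $\mathbf b$ are smooth, then $v$ is smooth by Schauder theory.
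\end{enumerate}


\section{The System for Local Minimizers}\label{section:approx}

This section is devoted to the following statement.

\begin{prop}\label{prop:system}
Assume \eqref{eq:H}, and let $u$ be a local minimizer of $\cF$. Then $u$ is locally Lipschitz and $V_u\in\cS_\theta(\Omega)$.
\end{prop}

We argue by approximation, and there are two difficulties. The functional is not convex, so a penalization is needed to select the given minimizer. Also, the smooth integrands converge only for almost every $t$, so we must show that the approximate minimizers do not concentrate on the exceptional values.

Put $\mu=1+\lambda$. We can write
\begin{equation}\label{eq:rep}
f(t,s)=\omega(t)\exp\int_1^s m(t,\sigma)\frac{d\sigma}{\sigma},\qquad\omega=f(\cdot,1),\quad m=\frac{sf_s}{f},
\end{equation}
and then \eqref{eq:H} says that $\lambda\le m\le\Lambda$ and $L^{-1}\le\omega\le L$. We call the integrand \emph{regular} if $\omega$ and $m$ are smooth with bounded derivatives of every order, $m=1$ for small $s$, and $m=\lambda$ for large $s$, with thresholds independent of $t$. In this case $F(t,|\xi|)$ is smooth on $\R\times\R^n$, its Hessian in $\xi$ is comparable to $(1+|\xi|)^{\mu-2}I$, and $f_t/f$ and $F_t/F$ are bounded.

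Fix a ball $B\Subset\Omega$. By \eqref{eq:growth}, $u\in W^{1,\mu}(B)$.

\begin{lem}\label{lem:approx}
There are regular integrands $F_j$ satisfying \eqref{eq:H} such that $f_j(t,\cdot)\to f(t,\cdot)$ in $C^1_{loc}(0,\infty)$ for a.e.\ $t$, and
$$
\limsup_{j\to\infty}\int_BF_j(u,|Du|)\le\cF(u,B).
$$
\end{lem}

\begin{proof}
Using cutoffs in $s$, we modify $m$ to a function $\tilde m_j$, continuous in $s$ and with values in $[\lambda,\Lambda]$, such that
$$
\tilde m_j=1\ \text{ for }s\le\tfrac1{2j},\qquad\tilde m_j=m\ \text{ for }\tfrac1j\le s\le j,\qquad\tilde m_j=\lambda\ \text{ for }s\ge2j,
$$
and $\tilde m_j\le m$ for $s\ge j$. Define $\tilde f_j$ and $\tilde F_j$ from $\omega$ and $\tilde m_j$ through \eqref{eq:rep}. Then $\tilde f_j\le f$ for $s\ge1/j$, and $\tilde f_j\le L$ for $s\le1$. Hence $\tilde F_j\le F+L/j$.

Now mollify $\omega$ in $t$, and $\tilde m_j$ in $(t,s)$, at a scale $\e<\frac1{4j}$. The resulting functions $\omega^\e$, $m_j^\e$ define a regular integrand $F_j^\e$ satisfying \eqref{eq:H}, and $F_j^\e\le C_j(1+s)^\mu$ uniformly in $\e$. We apply the Lebesgue differentiation theorem to $\omega$, and to $t\mapsto\tilde m_j(t,\cdot)$ as a map into the separable space $C([0,3j])$. It gives
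$$
\gamma_j^\e(t):=|\omega^\e(t)-\omega(t)|+\sup_{s>0}|m_j^\e(t,s)-\tilde m_j(t,s)|\to0\quad\text{as }\e\to0,
$$
for all $t$ outside a null set. Since $Du=0$ a.e.\ on the preimage of a null set, dominated convergence yields $\int_BF_j^\e(u,|Du|)\to\int_B\tilde F_j(u,|Du|)$.

Choose $\e_j$ so small that these two integrals differ by at most $1/j$, and that $\gamma_j^{\e_j}\le1/j$ on $[-j,j]$ outside a set of measure $2^{-j}$. By the Borel--Cantelli lemma, $F_j=F_j^{\e_j}$ has the required properties.
\end{proof}

Let $\psi(z)=\sqrt{1+z^2}-1$, and take $g_j\in C^\infty(\overline B)$ with $g_j\to u$ in $L^1(B)$. By the direct method, the functional
$$
I_j(v)=\int_B\big(F_j(v,|Dv|)+\psi(v-g_j)\big)\,dx
$$
has a minimizer $u_j$ in $u+W_0^{1,\mu}(B)$. Comparison with $u$ gives
\begin{equation}\label{eq:limsup}
\limsup_{j\to\infty}I_j(u_j)\le\cF(u,B).
\end{equation}
Each $I_j$ has standard $\mu$-growth, so $u_j$ is locally bounded \cite[Chapter 7]{Giu}, and then smooth by (R4). Where $Du_j\ne0$, its Euler--Lagrange equation is that of Lemma \ref{lem:system}, with
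$$
h_j=\psi'(u_j-g_j),\qquad|h_j|\le1 .
$$
Let $V_j$ be the field \eqref{eq:V} associated with $F_j$ and $u_j$, and put $E_j=|V_j|^2$. It is smooth, because $F_j$ is quadratic in $s$ near $s=0$. In the rest of this section, constants may also depend on $\lambda$, $\Lambda$, $L$, $B$ and $\sup_jI_j(u_j)$, but never on $j$.

\begin{lem}\label{lem:uniform}
The fields $V_j$ are locally uniformly bounded in $B$. Moreover, for $\delta>0$ and $\eta\in C_c^\infty(B)$,
\begin{equation}\label{eq:uniform}
\int_{\{|V_j|>\delta\}}\eta^2|DV_j|^2\le C\int_BE_j|D\eta|^2+C_{\delta,\eta}\int_Bh_j^2,
\end{equation}
where $C$ is independent of $\delta$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:system} and \ref{lem:algebra}, and by \eqref{eq:null},
\begin{equation}\label{eq:Ej}
\dv(\cA_jDE_j-E_jk_j\nu_j)\ge c|DV_j|^2-CE_jk_j^2\quad\text{in }\{E_j>0\}.
\end{equation}
By \eqref{eq:growth}, $|k_j|\le C_\delta|h_j|$ on $\{|V_j|\ge\delta/2\}$. Testing \eqref{eq:Ej} with $\eta^2(E_j-\ell)^+$, where $\ell\ge1$, we obtain
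$$
\int\eta^2|D(E_j-\ell)^+|^2\le C\int_{\{E_j>\ell\}}\big((\eta^2+|D\eta|^2)(E_j-\ell)^2+\eta^2\ell^2\big).
$$
Thus $E_j$ lies in a De Giorgi class with constants independent of $j$. By \cite[Theorems 7.2 and 7.3]{Giu}, $\sup_KE_j\le C_K(1+\int_BE_j)$ for compact $K\subset B$. The last integral is bounded, by \eqref{eq:growth} and \eqref{eq:limsup}.

Next we test \eqref{eq:Ej} with $\eta^2\phi(E_j)$, where $\phi$ is smooth and nondecreasing, $\phi=0$ on $[0,\delta^2/4]$ and $\phi=1$ on $[\delta^2,\infty)$. We have
$$
(\cA_jDE_j-E_jk_j\nu_j)\cdot DE_j\ge-CE_j^2k_j^2,\qquad|DE_j|\le2|V_j||DV_j| .
$$
The first inequality controls the term containing $\phi'$. The second, with Young's inequality, controls the term containing $D\eta$. This gives \eqref{eq:uniform}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
\emph{Step 1: compactness.}
Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and put $T_\delta(\xi)=\chi(|\xi|/\delta)\xi$. The Lipschitz constant of $T_\delta$ does not depend on $\delta$, and $|T_\delta(\xi)-\xi|\le2\delta$. By Lemma \ref{lem:uniform}, $T_\delta(V_j)$ is bounded in $W^{1,2}_{loc}(B)$ for each $\delta$. Hence $\{V_j\}$ is precompact in $L^2_{loc}(B)$. Also, the $u_j$ are bounded in $W^{1,\mu}(B)$ and locally equi-Lipschitz. Along a subsequence,
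$$
V_j\to V\ \text{ a.e.},\qquad u_j\to v\ \text{ locally uniformly and weakly in }W^{1,\mu}(B),
$$
where $V$ is locally bounded and $v\in u+W_0^{1,\mu}(B)$ is locally Lipschitz.

\emph{Step 2: no concentration on small sets of values.}
Let $K\subset B$ be compact, and let $N\subset\R$ be open and of finite measure. Put $\Psi(t)=|N\cap(-\infty,t)|$, and take $0\le\eta\in C_c^\infty(B)$ with $\eta=1$ on $K$. Then
$$
\int_{\{u_j\in N\}}\eta\,Du_j\cdot T_\delta(V_j)=-\int_B\Psi(u_j)\dv\big(\eta T_\delta(V_j)\big)\le C_{\delta,K}|N| .
$$
The product $Du_j\cdot T_\delta(V_j)$ is nonnegative, and it is at least $c_\delta>0$ where $|V_j|>2\delta$. Therefore
\begin{equation}\label{eq:nonconc}
|K\cap\{u_j\in N\}\cap\{|V_j|>2\delta\}|\le C_{\delta,K}|N| .
\end{equation}
Since $N$ is open, Fatou's lemma gives the same bound for $(v,V)$.

\emph{Step 3: convergence of the coefficients.}
For $\rho>0$ let $s$ be the solution of $e(t,s)=\rho^2$, and put
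$$
\Theta(t,\rho)=\big(s,F(t,s),a(t,s),b(t,s)\big).
$$
Define $\Theta_j$ in the same way from $F_j$. Each $\Theta_j$ is continuous. By Lemma \ref{lem:approx} and \eqref{eq:growth}, $\Theta_j(t,\cdot)\to\Theta(t,\cdot)$ locally uniformly in $(0,\infty)$ for a.e.\ $t$.

Let $M$ bound $|u_j|$ and $|V_j|$ on $K$. By Egorov's theorem there is an open set $N$ of arbitrarily small measure such that $\Theta_j\to\Theta$ uniformly on $([-M,M]\setminus N)\times[2\delta,M]$. In particular, the restriction of $\Theta$ to this compact set is continuous. Hence
$$
\mathbf 1_{\{u_j\notin N\}}\big|\Theta_j(u_j,|V_j|)-\Theta(v,|V|)\big|\to0\quad\text{a.e.\ in }K\cap\{v\notin N\}\cap\{|V|>2\delta\}.
$$
By Step 2, and since $|N|$ is arbitrarily small, $\Theta_j(u_j,|V_j|)\to\Theta(v,|V|)$ in measure on $K\cap\{|V|>2\delta\}$. Passing to a diagonal subsequence,
\begin{equation}\label{eq:Theta}
\Theta_j(u_j,|V_j|)\to\Theta(v,|V|)\quad\text{a.e.\ in }\{V\ne0\}.
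\end{equation}

\emph{Step 4: identification of the limit.}
On $\{V=0\}$, both $Du_j$ and $F_j(u_j,|Du_j|)$ tend to zero a.e., by \eqref{eq:growth}. Together with \eqref{eq:Theta}, this shows that $Du_j$ converges a.e.\ in $B$. The limit must be $Dv$. It follows that $V=V_v$, and that $F_j(u_j,|Du_j|)\to F(v,|Dv|)$ a.e. By Fatou's lemma, \eqref{eq:limsup} and the minimality of $u$,
$$
\cF(v,B)+\int_B\psi(v-u)\le\cF(u,B)\le\cF(v,B).
$$
Hence $v=u$ and $V=V_u$. In particular $h_j\to0$ in $L^2(B)$.

\emph{Step 5: passage to the limit.}
Letting $j\to\infty$ in \eqref{eq:uniform}, we find that $T_\delta(V)$ is bounded in $W^{1,2}_{loc}(B)$ uniformly in $\delta$. Thus $V\in W^{1,2}_{loc}(B)$.

Let $\phi\in C_c(\R^n\setminus\{0\})$, and take $\delta$ so small that $T_\delta$ is the identity near the support of $\phi$. Multiply \eqref{eq:div} and \eqref{eq:curl} for $V_j$ by $\phi(V_j)$. Since $D_i|V_j|=\nu_j\cdot D_iV_j$, the resulting relations are linear in $D(T_\delta(V_j))$, which converges weakly in $L^2_{loc}$. By \eqref{eq:Theta}, their coefficients converge boundedly a.e. The remaining term $\phi(V_j)|V_j|k_j$ tends to zero in $L^2$. Since $\phi$ is arbitrary, $V$ solves the system with $k=0$ a.e.\ in $\{V\ne0\}$, with $a$ and $b$ evaluated at $(u,|Du|)$. As $B$ was arbitrary, the proof is complete.
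\end{proof}


\section{H\"older Continuity of the Field (Proof of Theorem \ref{thm:main})}\label{section:holder}

Let $V\in\cS_\theta(\Omega)$. For concentric balls $B_r\Subset\Omega$ we write
$$
(V)_r=\fint_{B_r}V,\qquad\Phi(r)=\fint_{B_r}|V-(V)_r|^2,\qquad M(r)=\operatornamewithlimits{ess\,sup}_{B_r}|V|^2 .
$$
We begin with the nondegenerate scales.

\begin{lem}\label{lem:decay}
There are $\tau,\e_0\in(0,1)$, depending only on $n$ and $\theta$, such that if
\begin{equation}\label{eq:nondeg}
\Phi(r)\le\e_0^2|(V)_r|^2,
\end{equation}
then $\Phi(\tau^ir)\le4^{-i}\Phi(r)$ for every integer $i\ge0$.
\end{lem}

\begin{proof}
It suffices to treat $i=1$, provided that $\e_0\le\frac12\tau^{n/2}$. Indeed, we then have $|(V)_{\tau r}-(V)_r|\le\tau^{-n/2}\Phi(r)^{1/2}\le\frac12|(V)_r|$, so \eqref{eq:nondeg} holds again at radius $\tau r$.

We may assume that $\Phi(r)>0$ and, by scaling, that $r=1$ and that $\xi=(V)_1$ is a unit vector. Put $\e^2=\Phi(1)$. By Lemma \ref{lem:basic}(b) and the Sobolev--Poincar\'e inequality,
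$$
\Big(\fint_{B}|DV|^2\Big)^{\frac12}\le C\Big(\fint_{2B}|DV|^{\frac{2n}{n+2}}\Big)^{\frac{n+2}{2n}}\quad\text{whenever }2B\subset B_1 .
$$
Gehring's lemma \cite[Chapter 6]{Giu} gives an exponent $l=l(n,\theta)>2$ such that
$$
\|DV\|_{L^l(B_{1/2})}\le C\|DV\|_{L^2(B_{3/4})}\le C\e .
$$
Let $G$ be as in Lemma \ref{lem:basic}(c), and put $\gamma=2(l-2)/l$. Since $\min\{1,|V-\xi|\}^{2l/(l-2)}\le|V-\xi|^2$, H\"older's inequality yields $\int_{B_{1/2}}|G|^2\le C\e^{2+\gamma}$.

Let $w\in\rho+W_0^{1,2}(B_{1/2})$ solve $\dv(\cA Dw)=0$. Then $\int_{B_{1/2}}|D(\rho-w)|^2\le C\e^{2+\gamma}$ and $\int_{B_{1/2}}|Dw|^2\le C\e^2$. By (R3),
\begin{equation}\label{eq:Drho}
\int_{B_r}|D\rho|^2\le C\e^2(r^d+\e^\gamma)\quad\text{for }0<r\le\tfrac12 .
\end{equation}

We now pass from $\rho$ to $V$. We have
$$
\Delta V^i=\sum_jD_j(D_jV^i-D_iV^j)+D_i\dv V .
$$
By \eqref{eq:div} and \eqref{eq:curl}, the right-hand side is the divergence of a field bounded by $C|D\rho|$. Comparing $V$ with its harmonic replacement in $B_r$, we obtain
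$$
\int_{B_{\kappa r}}|DV|^2\le C_1\kappa^n\int_{B_r}|DV|^2+C\int_{B_r}|D\rho|^2\quad\text{for }0<\kappa<1 .
$$
Since $d<n$, we can fix $\kappa$ with $C_1\kappa^n\le\frac12\kappa^d$. Put $r_i=\frac12\kappa^i$ and $y_i=r_i^{-d}\int_{B_{r_i}}|DV|^2$. Then $y_0\le C\e^2$. By \eqref{eq:Drho}, $y_{i+1}\le\frac12y_i+C\e^2$ as long as $\e^\gamma\le r_i^d$. For such $i$ we get $y_i\le C\e^2$, and the Poincar\'e inequality gives
$$
\Phi(r_i)\le C_2r_i^{d-n+2}\e^2 .
$$
Since $d>n-2$, we can choose $\tau=r_i$ with $C_2\tau^{d-n+2}\le\frac14$. It remains to take $\e_0\le\frac12\tau^{n/2}$ with $\e_0^\gamma\le\tau^d$.
\end{proof}

Next we show that a scale is nondegenerate unless the supremum of $|V|$ drops by a fixed factor.

\begin{lem}\label{lem:alt}
There is $\delta=\delta(n,\theta)\in(0,1)$ such that, for every ball $B_r\Subset\Omega$, either $M(r/4)\le(1-\delta)M(r)$, or \eqref{eq:nondeg} holds at radius $r/4$.
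\end{lem}

\begin{proof}
By scaling we may assume that $r=1$, $M(1)=1$ and $M(\frac14)>1-\delta$. The function $w=1-|V|^2$ takes values in $[0,1]$ in $B_1$, and by Lemma \ref{lem:basic}(a),
\begin{equation}\label{eq:super}
-\dv(\cA Dw)\ge c|DV|^2 .
\end{equation}
By (R2), $\int_{B_{1/2}}w\le C\delta$. Let $\eta\in C_c^\infty(B_{1/2})$ be a cutoff function with $\eta=1$ on $B_{1/4}$. Testing \eqref{eq:super} with $\eta^2/(w+\delta)$ gives $\int\eta^2|Dw|^2(w+\delta)^{-2}\le C$. Testing it with $\eta^2$, we then obtain
$$
\int_{B_{1/4}}|DV|^2\le C\int\eta|Dw|\le C\Big(\int_{B_{1/2}}(w+\delta)^2\Big)^{1/2}\le C\delta^{1/2}.
$$
Hence $\Phi(\frac14)\le C\delta^{1/2}$, while
$$
|(V)_{1/4}|^2=1-\fint_{B_{1/4}}w-\Phi(\tfrac14)\ge1-C\delta^{1/2}.
$$
The claim follows for small $\delta$.
\end{proof}

\begin{prop}\label{prop:holder}
There is $\alpha=\alpha(n,\theta)\in(0,1)$ such that, for every $V\in\cS_\theta(\Omega)$ and every ball $B_{2R}\Subset\Omega$,
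$$
\sup_{B_R}|V|^2+R^{2\alpha}[V]^2_{C^{0,\alpha}(B_R)}+R^2\fint_{B_R}|DV|^2\le C\fint_{B_{2R}}|V|^2 .
$$
\end{prop}

\begin{proof}
Take $R=1$. By Lemma \ref{lem:basic}(a) and (R1), the essential supremum $M_0$ of $|V|^2$ over $B_{3/2}$ is at most $C\int_{B_2}|V|^2$. The bound for $DV$ is Lemma \ref{lem:basic}(b).

Choose $\alpha$ with $4^{-2\alpha}\ge1-\delta$ and $\tau^{2\alpha}\ge\frac14$. Consider the balls of radii $r_i=\frac12 4^{-i}$ centered at a point of $B_1$. Let $i_0\le\infty$ be the first index with $M(r_{i_0+1})>(1-\delta)M(r_{i_0})$. Then $M(r_i)\le(1-\delta)^iM_0$ for $i\le i_0$, and therefore
$$
\Phi(r)\le M(r)\le Cr^{2\alpha}M_0\quad\text{for }r_{i_0+1}\le r\le\tfrac12 .
$$
If $i_0=\infty$, this holds for all $0<r\le\frac12$. If $i_0<\infty$, Lemmas \ref{lem:alt} and \ref{lem:decay} give
$$
\Phi(r)\le C\Big(\frac r{r_{i_0+1}}\Big)^{2\alpha}\Phi(r_{i_0+1})\le Cr^{2\alpha}M_0\quad\text{for }r<r_{i_0+1}.
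$$
Campanato's characterization of H\"older continuity completes the proof.
\end{proof}

By Propositions \ref{prop:system} and \ref{prop:holder}, the field $V_u$ of a local minimizer has a H\"older continuous representative, which we use from now on. Although $u$ need not be of class $C^1$, this suffices for an implicit function theorem.

\begin{lem}\label{lem:graph}
Let $u$ be a local minimizer and $V=V_u$. Suppose that $V\ne0$ and $|\nu-\nu(z)|\le\frac12$ in $B_r(z)\subset\Omega$. Then $u$ is strictly increasing in the direction $\nu(z)$ in this ball. Each set $\{u=t\}\cap B_r(z)$ is the graph of a $1$-Lipschitz function of class $C^{1,\alpha}_{loc}$ over an open subset of $\nu(z)^\perp$.
\end{lem}

\begin{proof}
We have $Du=|Du|\nu$ a.e., and by \eqref{eq:growth} the factor $|Du|$ is locally bounded away from zero in $B_r(z)$. By mollification, $u(y)>u(x)$ whenever $(y-x)\cdot\nu>0$ on a segment $[x,y]\subset B_r(z)$. This gives the monotonicity. Since $u$ is continuous, each level set is a graph over an open set.

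It also shows that, if $u(x)=u(y)$, then $(y-x)\cdot\nu$ vanishes somewhere on $[x,y]$. Hence
$$
|(y-x)\cdot\nu(z)|\le\tfrac12|y-x|,\qquad|(y-x)\cdot\nu(x)|=O(|y-x|^{1+\alpha}).
$$
So the graph is $1$-Lipschitz and everywhere differentiable, and its unit normal is the H\"older continuous field $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $|V_u|^2\le\Lambda F(u,|Du|)$, estimate \eqref{eq:main} follows from Propositions \ref{prop:system} and \ref{prop:holder}. The assertion on the level sets follows from Lemma \ref{lem:graph}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:J}]
Here $F(t,s)=s^p$ for $t>0$ and $F(t,s)=s^q$ for $t\le0$. With $V=V_u$ we have, almost everywhere,
$$
Du=\Big(\frac{|V|^2}{p-1}\Big)^{\frac1p}\nu\ \text{ in }\{u>0\},\qquad Du=\Big(\frac{|V|^2}{q-1}\Big)^{\frac1q}\nu\ \text{ in }\{u\le0\}.
$$
Both right-hand sides belong to $C^{0,\beta}_{loc}(\Omega)$. This proves (a), and also the second case of (b). The first case of (b) follows from Lemma \ref{lem:graph}.

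For (c), we let $R\to\infty$ in \eqref{eq:main} and find that $V$ is constant. If $V=0$, then $u$ is constant. Otherwise the formulas above show that $u$ is an increasing function of $x\cdot\nu$, with constant slope $c_+$ in the positive phase and $c_-$ in the negative one, where $(p-1)c_+^p=|V|^2=(q-1)c_-^q$.
\end{proof}


\section{Structure of the Free Boundary in the Plane (Proof of Theorem \ref{thm:plane})}\label{section:plane}

We need three facts from \cite[Chapters 3 and 5]{AIM}. Let $\phi\in W^{1,2}_{loc}$ be a planar map with $|D\phi|^2\le C\det D\phi$ a.e. First, $\phi$ has locally a Stoilow factorization $\phi=g\circ\chi$, where $\chi$ is a quasiconformal homeomorphism of $\mathbb C$ and $g$ is holomorphic. Next, if $\chi(0)=0$, quasisymmetry gives $\sup_{B_{4|x|}}|\chi|\le C|\chi(x)|$. Finally, $\chi^{-1}$ is locally H\"older continuous. In this section constants may depend on $u$ and on the point under consideration.

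\begin{proof}[Proof of Theorem \ref{thm:plane}]
Write $V=V_u$. For $n=2$ we have $Q(DV)=-2\det DV$. By \eqref{eq:coercive}, the map $\phi=V^1-iV^2$ satisfies $|D\phi|^2\le C\det D\phi$. By the factorization, each zero of $\phi$ is either isolated or interior to the zero set. Since $\Omega$ is connected and $u$ is not constant, $\Sigma(u)$ is locally finite.

Suppose that $0\in\Sigma(u)$, and normalize $\chi(0)=0$. Near the origin $|V|$ is comparable to $|\chi|^k$, for some integer $k\ge1$. Hence $|V(x)|\ge c|x|^N$ for some $N$, and
$$
\sup_{B_{4|x|}}|V|\le C|V(x)|\quad\text{for small }|x| .
$$
By Proposition \ref{prop:holder},
$$
|V(y)-V(x)|\le C\Big(\frac{|y-x|}{|x|}\Big)^\alpha|V(x)|\quad\text{for }y\in B_{2|x|}.
$$
So there is $\kappa>0$ such that Lemma \ref{lem:graph} applies in $B_{\kappa|x|}(x)$ for all small $x\ne0$. The annulus $B_{2r}\setminus B_r$ is covered by a bounded number of these balls, and in each of them every level set has length at most $Cr$. Summing over dyadic annuli, we obtain
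$$
H^1(\{u=t\}\cap B_R)\le CR\quad\text{for all }t\in\R\text{ and all small }R .
$$
Near a point outside $\Sigma(u)$ the same bound follows directly from Lemma \ref{lem:graph}. A finite covering gives the bound on compact sets.

It remains to describe $\Gamma=\{u=u(0)\}\cap B_R$, where $R$ is so small that $\Sigma(u)\cap\overline{B_R}=\{0\}$. This set contains no Jordan curve. Otherwise, replacing $u$ by the constant $u(0)$ inside the curve would give a Lipschitz competitor, and minimality would force $V=0$ in a nonempty open set.

By Lemma \ref{lem:graph}, $\Gamma\setminus\{0\}$ is a one-dimensional $C^1$-submanifold, relatively closed in $B_R\setminus\{0\}$. Its components are therefore open arcs of finite length. Each end of such an arc converges either to $0$ or to a point of $\partial B_R$, and the two ends cannot both converge to $0$. Thus every component that meets $B_{R/2}$ has length at least $R/2$, and there are finitely many of these. Those that do not end at $0$ stay at a positive distance from it. This finishes the proof.
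\end{proof}


\section{Critical Values in Dimension Three (Proof of Theorem \ref{thm:sard})}\label{section:sard}

Here $D$ denotes the covariant derivative of the given metric, and balls are geodesic balls. The statement is local. We therefore fix a point $x_0$ and a small $R>0$ such that the closure of $B_{3R}=B_{3R}(x_0)$ lies in a normal coordinate chart. Constants may depend on $p$, $R$ and the metric.

We first localize the Gauss--Bonnet theorem. It is essential that the error term is only linear in the curvature.

\begin{lem}\label{lem:GB}
Let $S$ be a smooth surface, properly embedded in $B_{3R}$ and without compact components. Let $A$ be its second fundamental form and $\cK$ its Gauss curvature. Let $\zeta$ be a smooth nonincreasing function of $\varrho=\dist(\cdot,x_0)$, equal to $1$ in $B_R$ and to $0$ outside $B_{2R}$. Then
$$
\int_S\zeta\cK\,dH^2\le C\int_S|D\zeta|(1+|A|)\,dH^2,
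$$
with $C$ independent of $S$.
\end{lem}

\begin{proof}
For a.e.\ $r\in(R,2R)$ the surface is transversal to $\partial B_r$. Then $S_r=S\cap\overline{B_r}$ is a compact surface whose boundary $\gamma_r$ consists of finitely many closed curves, say $N_r$. Each component of $S_r$ has nonempty boundary, and hence Euler characteristic at most one. Let $\vec\kappa$ be the curvature vector of $\gamma_r$ in the ambient manifold. The Gauss--Bonnet theorem gives
$$
\int_{S_r}\cK\le2\pi N_r+\int_{\gamma_r}|\vec\kappa| .
$$
By Fenchel's theorem, a closed curve in $\R^3$ has total curvature at least $2\pi$. In the chart, the Euclidean curvature of $\gamma_r$ is at most $C(1+|\vec\kappa|)$. Hence $N_r\le C\int_{\gamma_r}(1+|\vec\kappa|)$.

The vector $\vec\kappa$ lies in the plane spanned by $D\varrho$ and a unit normal $\nu$ of $S$. Since $\gamma_r$ lies on both $S$ and $\partial B_r$, we have $|\vec\kappa\cdot\nu|\le|A|$ and $|\vec\kappa\cdot D\varrho|\le C$. The sine of the angle between $\nu$ and $D\varrho$ is $|D_S\varrho|\le1$, where $D_S$ is the tangential gradient. Consequently
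$$
\int_{S_r}\cK\le C\int_{\gamma_r}\frac{1+|A|}{|D_S\varrho|}.
$$
We multiply by $|\zeta'(r)|$, integrate in $r$, and use the coarea formula on $S$.
\end{proof}

In $\R^3$ and for $p<3$, the next lemma follows from the estimate of Sarsa \cite{Sar}, which is based on a pointwise inequality. Lemma \ref{lem:GB} removes the restriction on $p$.

\begin{lem}\label{lem:half}
Let $u$ be as in Theorem \ref{thm:sard}. Then $|Du|^{1/2}\in W^{1,2}(B_R)$.
\end{lem}

\begin{proof}
Let $v=v_\e$ minimize $\int_{B_{3R}}(\e+|Dv|^2)^{p/2}$ in $u+W_0^{1,p}(B_{3R})$. By the maximum principle and (R4), $v$ is smooth. By the convergence of the energies and uniform convexity, $v_\e\to u$ in $W^{1,p}(B_{3R})$ as $\e\to0$.

We work in the open set $U=\{s>0\}$, where $s=|Dv|$. Put $\nu=Dv/s$, $H=\dv\nu$, $s_\nu=\nu\cdot Ds$ and $D's=Ds-s_\nu\nu$. Let $A$ and $\cK$ refer to the level sets of $v$. The equation for $v$ reads
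$$
sH=-ms_\nu,\qquad m=1+\frac{(p-2)s^2}{\e+s^2},
$$
and $m$ lies between $1$ and $p-1$. We also have
$$
sD_\nu\nu=D's,\qquad|D^2v|^2=s^2|A|^2+2|D's|^2+s_\nu^2 .
$$
The Riemannian form of \eqref{eq:null}, applied to the unit field $\nu$, is
$$
\dv(D_\nu\nu-H\nu)=|A|^2-H^2+\Ric(\nu,\nu).
$$
Thus the field $Y=s(D_\nu\nu-H\nu)=D's+ms_\nu\nu$ satisfies
\begin{equation}\label{eq:divY}
\dv Y=\frac{|D's|^2+ms_\nu^2}{s}+s\big(|A|^2-H^2+\Ric(\nu,\nu)\big).
\end{equation}
By the Gauss equation, $|A|^2-H^2\ge-2\cK-C$. Let $\kappa=(2\max\{1,p-1\})^{-1}$. We keep the fraction $\kappa$ of the term $s(|A|^2-H^2)$ and apply the Gauss equation to the rest. Since $\kappa sH^2\le ms_\nu^2/(2s)$, we obtain
\begin{equation}\label{eq:divY-K}
\dv Y\ge c\frac{|D^2v|^2}{s}-2(1-\kappa)s\cK-Cs\quad\text{in }U,
\end{equation}
with $c$ and $C$ independent of $\e$.

Before integrating \eqref{eq:divY-K}, we check that its terms are integrable for fixed $\e$. Where $s$ is small in terms of $\e$ we have $m\le\frac32$. Since $H^2\le2|A|^2$, at those points
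$$
s(|A|^2-H^2)\ge\tfrac15s|A|^2-\tfrac35sH^2\ge\tfrac15s|A|^2-\tfrac9{10}\,\frac{ms_\nu^2}{s}.
$$
In the rest of $\overline{B_{2R}}\cap U$, all terms in \eqref{eq:divY} are bounded. Hence
\begin{equation}\label{eq:divY-e}
\dv Y\ge c\frac{|D^2v|^2}{s}-C_\e\quad\text{in }B_{2R}\cap U .
\end{equation}
Let $\eta$ be a smooth nonincreasing function of $\varrho$, equal to $1$ in $B_R$ and to $0$ outside $B_{2R}$. Let $\chi$ be the cutoff from Section \ref{section:approx}. Since $Y\cdot Ds\ge0$, integration by parts gives
$$
\int_U\eta^2\chi(s/\delta)\dv Y\le C\int_U\eta|D\eta||D^2v|<\infty .
$$
Let $\delta\to0$. By \eqref{eq:divY-e} and monotone convergence, $\eta^2\dv Y$ and $\eta^2|D^2v|^2/s$ are integrable in $U$. So is $\eta^2s\cK$, because $|\cK|\le C(1+|A|^2)$. Moreover,
\begin{equation}\label{eq:intY}
\int_U\eta^2\dv Y\le C\int_U\eta|D\eta||D^2v| .
\end{equation}

Since $v$ is smooth, almost every $t$ is a regular value of $v$. For such $t$ the surface $\{v=t\}$ has no compact component. Indeed, such a component would bound an open set compactly contained in $B_{3R}$. By the maximum principle $v$ would be constant in that set, and $Dv$ would vanish on its boundary. Lemma \ref{lem:GB} with $\zeta=\eta^2$ and the coarea formula now give
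\begin{equation}\label{eq:intK}
\int_U\eta^2s\cK=\int_\R\int_{\{v=t\}}\eta^2\cK\,dH^2\,dt\le C\int_U\eta|D\eta|(s+|D^2v|).
\end{equation}
Combining \eqref{eq:divY-K}, \eqref{eq:intY} and \eqref{eq:intK} with Young's inequality, we arrive at
$$
\int_{B_R\cap U}\frac{|D^2v|^2}{|Dv|}\le C\int_{B_{2R}}|Dv|,
$$
with $C$ independent of $\e$. Therefore the functions $(|Dv_\e|^{1/2}-\delta)^+$ are bounded in $W^{1,2}(B_R)$, uniformly in $\delta,\e\in(0,1)$. We let $\delta\to0$ and then $\e\to0$.
\end{proof}

The exponent $\frac12$ is dictated by scaling: in dimension three, the Dirichlet energy of $|Du|^{1/2}$ has the same units as $u$. At a critical point it actually controls the oscillation of $u$.

\begin{lem}\label{lem:osc}
Put $w=|Du|^{1/2}$. If $x\in\overline{B_{R/2}}$, $Du(x)=0$ and $r<R/4$, then
$$
\osc_{B_r(x)}u\le C\int_{B_{2r}(x)}|Dw|^2 .
$$
\end{lem}

\begin{proof}
Let $P=\fint_{B_{2r}(x)}|Du|$, which we may assume to be positive. Rescale $B_{2r}(x)$ to unit size, subtract the mean of $u$, and divide by $rP$. The resulting function is $p$-harmonic for a uniformly smooth metric, and it is bounded in $L^1$ by the Poincar\'e inequality. By the local maximum estimate \cite[Theorem 7.3]{Giu} and (R4), it obeys a uniform interior $C^{1,\gamma}$ bound for some $\gamma>0$. Since $Du(x)=0$, this means that
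\begin{equation}\label{eq:C1a}
w(y)^2=|Du(y)|\le C\Big(\frac{\dist(x,y)}{r}\Big)^\gamma P\quad\text{for }y\in B_r(x).
\end{equation}
Fix $\delta>0$, independent of $x$ and $r$, such that $w^2\le P/4$ in $B_{\delta r}(x)$. By the Poincar\'e inequality,
$$
P=\fint_{B_{2r}(x)}w^2\le2\Big(\fint_{B_{\delta r}(x)}w\Big)^2+Cr^2\fint_{B_{2r}(x)}|Dw|^2\le\frac P2+\frac Cr\int_{B_{2r}(x)}|Dw|^2 .
$$
By \eqref{eq:C1a} we have $\osc_{B_r(x)}u\le CrP$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sard}]
The set $Z=\{Du=0\}\cap\overline{B_{R/2}}$ is compact. For $r<R/4$, let $\{x_i\}$ be a maximal $r$-separated subset of $Z$. The balls $B_r(x_i)$ cover $Z$, and the balls $B_{2r}(x_i)$ have bounded overlap. By Lemma \ref{lem:osc},
$$
|u(Z)|\le\sum_i\osc_{B_r(x_i)}u\le C\int_{\{\dist(\cdot,Z)<2r\}}|Dw|^2 .
$$
By Lemma \ref{lem:half}, the last integral converges to $\int_Z|Dw|^2$ as $r\to0$. This limit is zero, since the Sobolev function $w$ vanishes on $Z$. Hence $|u(Z)|=0$. Countably many balls of this kind cover the manifold, so the set of all critical values is null. Finally, $u$ is smooth where $Du\ne0$, and therefore every regular level set is a smooth surface.
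\end{proof}


\begin{thebibliography}{AMMO22}

\bibitem[AMMO22]{AMMO}
V. Agostiniani, C. Mantegazza, L. Mazzieri and F. Oronzio,
{\it Riemannian Penrose inequality via nonlinear potential theory},
arXiv:2205.11642.

\bibitem[AIM09]{AIM}
K. Astala, T. Iwaniec and G. Martin,
{\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane},
Princeton University Press, 2009.

\bibitem[BPP24]{BPP}
L. Benatti, A. Pluda and M. Pozzetta,
{\it Fine properties of nonlinear potentials and a unified perspective on monotonicity formulas},
arXiv:2411.06462.

\bibitem[BI87]{BI}
B. Bojarski and T. Iwaniec,
{\it $p$-harmonic equation and quasiregular mappings},
Banach Center Publ. {\bf 19} (1987), 25--38.

\bibitem[CDS18]{CDS}
L. Caffarelli, D. De Silva and O. Savin,
{\it Two-phase anisotropic free boundary problems and applications to the Bellman equation in 2D},
Arch. Ration. Mech. Anal. {\bf 228} (2018), 477--493.

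\bibitem[CGS94]{CGS}
L. Caffarelli, N. Garofalo and F. Seg\`ala,
{\it A gradient bound for entire solutions of quasi-linear equations and its consequences},
Comm. Pure Appl. Math. {\bf 47} (1994), 1457--1473.

\bibitem[CKS21]{CKS}
M. Colombo, S. Kim and H. Shahgholian,
{\it A transmission problem with $(p,q)$-Laplacian},
arXiv preprint, 2021; Comm. Partial Differential Equations {\bf 48} (2023).

\bibitem[CM15]{CM}
M. Colombo and G. Mingione,
{\it Regularity for double phase variational problems},
Arch. Ration. Mech. Anal. {\bf 215} (2015), 443--496.

\bibitem[DF03]{DF}
G. Dal Maso and H. Frankowska,
{\it Autonomous integral functionals with discontinuous nonconvex integrands: Lipschitz regularity of minimizers, DuBois--Reymond necessary conditions, and Hamilton--Jacobi equations},
Appl. Math. Optim. {\bf 48} (2003), 39--66.

\bibitem[DK18]{DK}
S. Dipierro and A. L. Karakhanyan,
{\it Stratification of free boundary points for a two-phase variational problem},
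Adv. Math. {\bf 328} (2018), 40--81.

\bibitem[DPZZ20]{DPZZ}
H. Dong, F. Peng, Y. R.-Y. Zhang and Y. Zhou,
{\it Hessian estimates for equations involving $p$-Laplacian via a fundamental inequality},
Adv. Math. {\bf 370} (2020), 107212.

\bibitem[FL26]{FL}
F. Ferrari and C. Lederman,
{\it Lipschitz regularity of solutions to two-phase $p$-Laplacian free boundary problems with right hand side},
arXiv:2603.15024.

\bibitem[GM86]{GM}
M. Giaquinta and G. Modica,
{\it Remarks on the regularity of the minimizers of certain degenerate functionals},
Manuscripta Math. {\bf 57} (1986), 55--99.

\bibitem[GT01]{GT}
D. Gilbarg and N. S. Trudinger,
{\it Elliptic Partial Differential Equations of Second Order},
Springer, Berlin, 2001.

\bibitem[Giu03]{Giu}
E. Giusti,
{\it Direct Methods in the Calculus of Variations},
World Scientific, River Edge, NJ, 2003.

\bibitem[HO22]{HO}
P. H\"ast\"o and J. Ok,
{\it Maximal regularity for local minimizers of non-autonomous functionals},
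J. Eur. Math. Soc. {\bf 24} (2022), 1285--1334.

\bibitem[KS26]{KSi}
E. Kauranen and J. Siltakoski,
{\it Entire $p$-harmonic functions with an isolated critical point and failure of $C^1$-regularity of the natural gradient},
arXiv:2609.29122.

\bibitem[KS23]{KS}
S. Kim and H. Shahgholian,
{\it Almost minimizers to a transmission problem for $(p,q)$-Laplacian},
arXiv:2301.08624.

\bibitem[Man88]{Man}
J. J. Manfredi,
{\it $p$-harmonic functions in the plane},
Proc. Amer. Math. Soc. {\bf 103} (1988), 473--479.

\bibitem[Mod85]{Mod}
L. Modica,
{\it A gradient bound and a Liouville theorem for nonlinear Poisson equations},
Comm. Pure Appl. Math. {\bf 38} (1985), 679--684.

\bibitem[Sar20]{Sar}
S. Sarsa,
{\it Note on an elementary inequality and its application to the regularity of $p$-harmonic functions},
arXiv:2009.10102.

\bibitem[Ste22]{Ste}
D. Stern,
{\it Scalar curvature and harmonic maps to $S^1$},
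J. Differential Geom. {\bf 122} (2022), 259--269.

\bibitem[Tol84]{Tol}
P. Tolksdorf,
{\it Regularity for a more general class of quasilinear elliptic equations},
J. Differential Equations {\bf 51} (1984), 126--150.

\bibitem[Uhl77]{Uhl}
K. Uhlenbeck,
{\it Regularity for a class of non-linear elliptic systems},
Acta Math. {\bf 138} (1977), 219--240.

\bibitem[Ura68]{Ura}
N. N. Ural'tseva,
{\it Degenerate quasilinear elliptic systems},
Zap. Nau\v cn. Sem. LOMI {\bf 7} (1968), 184--222.

\end{thebibliography}

\end{document}
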